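\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Orbital instability and unbounded Sobolev norms]{Orbital instability and unbounded Sobolev norms for the $L^2$-subcritical non-linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<1+\frac4{n+1}$. We show that the equation $iu_t+\Delta u=\pm|u|^{p-1}u$ on $\R^n$ obeys no uniform-in-time Sobolev bounds except those given by conservation of mass and energy. Generic solutions are unbounded in $H^s$, both for $0<s<1$ and for $s>1$. In particular the ground state cylinder, which is stable in $H^1$, is unstable in $H^s$ for every other $s>0$. For the defocusing equation on the line the range of $p$ is sharp: we prove that all $H^2$ solutions stay bounded when $p\ge3$.
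\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long-time behavior of solutions $u:\R^n\times\R\to\C$ of
\begin{equation}\label{nls}
iu_t+\Delta u=F(u),\qquad u(x,0)=u_0(x),\qquad F(u):=\mu|u|^{p-1}u .
\end{equation}
Here $n\ge1$, $p>1$, and $\mu=+1$ (\emph{defocusing}) or $\mu=-1$ (\emph{focusing}). Except in Theorem \ref{main-3}, our results concern \emph{$L^2$-subcritical} powers $p<1+\frac4n$.

For such $p$ every $u_0\in L^2$ gives rise to a unique global solution in the Strichartz class \cite{tsutsumi}. If $u_0\in H^s$ with $0\le s\le1$ or $s=2$, then $\|u(t)\|_{H^s}$ is bounded on bounded time intervals (see \cite[Chapters 4 and 5]{caz}). Conservation of mass and energy, with the Gagliardo--Nirenberg inequality, gives the uniform bound $\sup_t\|u(t)\|_{H^s}\le C(\|u_0\|_{H^{s_0}})$ whenever
\begin{equation}\label{trivial}
s\le0\le s_0\qquad\text{or}\qquad s\le1\le s_0 .
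\end{equation}
We ask whether there are any other bounds of this kind. In particular, can one interpolate between mass and energy?

Table \ref{old} lists some earlier results. The uniform bounds in it come from scattering or from complete integrability. Neither is available for general data in the non-integrable $L^2$-subcritical case.

\begin{table}[ht]
\begin{tabular}{|l|l|}\hline
Equation & Behavior of $\|u(t)\|_{H^s}$\\ \hline
defocusing, $s_c<1$ & at most polynomial growth, $s<1$ near $1$ \cite{ckstt}\\ \hline
defocusing, $0<s_c<1$, $n\ge3$ & bounded, $s<1$ near $1$ \cite{vz}, \cite{mmsz}\\ \hline
defocusing, $0<s_c<1$, $n=2,3$, $p$ odd & bounded, $s>s_c$ \cite{sz}, \cite{wang}\\ \hline
$n=1$, $p=3$, either sign & bounded, $s>-\frac12$ \cite{kt1}; see also \cite{kvz}\\ \hline
\end{tabular}
\smallskip
\caption{Known bounds for data in $H^s$. Here $s_c:=\frac n2-\frac2{p-1}$.}\label{old}
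\end{table}

Our first result says that for small powers the list \eqref{trivial} is complete.

\begin{theorem}\label{main-1}
Let $1<p<1+\frac4{n+1}$ and $\mu=\pm1$. Let $s_0,s$ be real numbers for which \eqref{trivial} fails. Then for all $\sigma,K>0$ there are a Schwartz function $u_0$ and a time $T\ge K$ such that the solution of \eqref{nls} obeys
$$\|u_0\|_{H^{s_0}}\le\sigma,\qquad \|u(T)\|_{H^s}\ge K .$$
\end{theorem}

One can take $s_0=s$ for any real $s\ne0,1$. Individual solutions are unbounded as well, and this is the typical behavior in the sense of Baire. Write $H^\infty$ for the Fr\'echet space $\bigcap_mH^m$.

\begin{theorem}\label{main-2}
Let $1<p<1+\frac4{n+1}$, $\mu=\pm1$ and $0\le s_0\le\infty$. Put $s_*:=0$ if $s_0<1$, and $s_*:=1$ if $s_0\ge1$. Then for all $u_0$ in a dense $G_\delta$ subset of $H^{s_0}$,
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\limsup_{t\to-\infty}\|u(t)\|_{H^s}=\infty\qquad\text{for every }s>s_* .$$
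\end{theorem}

This growth is not a loss of regularity caused by the limited smoothness of $F$. For example, a generic datum in $H^\infty$ has a solution whose $H^2$ norm is finite at each time and unbounded.

Growth of Sobolev norms has mostly been studied on domains with compact directions. For the cubic equation on $\T^2$, large finite growth was found in \cite{ckstt:torus} for $s>1$ and in \cite{ghhmp} for $0<s<1$. Unbounded orbits were constructed on $\R\times\T^d$, $d\geq 2$, in \cite{hptv}, and on $\T^2$ in the recent preprint \cite{chen}. On $\R^n$ they are known for the logarithmic non-linearity \cite{cg}. To our knowledge, Theorem \ref{main-2} gives the first examples for an $L^2$-subcritical power on $\R^n$. When $n\ge2$ it includes short-range powers $p>1+\frac2n$, for which defocusing solutions with $u_0\in H^1$ and $xu_0\in L^2$ scatter in $H^1$ \cite{bgtv}.

We turn to orbital stability. In the focusing case let $Q$ be the ground state, that is, the positive radial Schwartz solution of $\Delta Q-Q+Q^p=0$, and let
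$$\Sigma:=\{e^{i\theta}Q(\cdot-x_0):\theta\in\R,\ x_0\in\R^n\}.$$
This cylinder is stable in $H^1$ \cite{cl}, \cite{wein}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt:1d}, \cite{ckstt} began the study of its stability in $H^s$ for $0<s<1$. They showed in \cite{ckstt} that, for $s$ near $1$, a solution starting within $\sigma$ of $\Sigma$ stays in a fixed ball of $H^s$ for a time $\sigma^{-C}$. They also noted that at $s=0$ and $s=1$ this holds for all time, with no apparent way to interpolate. For $n=1$, $p=3$, stability for all time was later proved by integrable methods \cite{mp}, \cite{kt2}. Since $\Sigma$ is bounded in every $H^s$, Theorem \ref{main-2} shows that in general it is false.

\begin{corollary}\label{unstable}
Let $1<p<1+\frac4{n+1}$, $\mu=-1$, and $s>0$, $s\ne1$. For every $\sigma>0$ there is a solution with $\|u_0-Q\|_{H^s}<\sigma$ and
$\limsup_{t\to\infty}\dist_{H^s}(u(t),\Sigma)=\infty$.
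\end{corollary}

Our last result shows that the restriction on $p$ cannot be relaxed when $n=1$.

\begin{theorem}\label{main-3}
Let $n=1$, $\mu=+1$, $p\ge3$ and $u_0\in H^2$. Then
$$\sup_{t\in\R}\|\partial_x^2u(t)\|_2\le\|\partial_x^2u_0\|_2+C(p,\|u_0\|_{H^1}).$$
\end{theorem}

Thus all $H^2$ solutions of the defocusing equation on the line are bounded in $H^2$ if and only if $p\ge3$. The new case of Theorem \ref{main-3} is $3<p<5$, since boundedness follows from integrability when $p=3$ and from scattering when $p\ge5$.

We now describe the proof of Theorem \ref{main-1}. As $F$ is not a polynomial, it has resonances of every order. We use a single resonance, in which two waves of frequency about $\pm\sqrt{2J}$, riding on a background of frequency zero, feed a wave of frequency $2J$. The coupling is very weak. However, suitable quadratic phases on the first two waves sweep the system slowly through the resonance. The phases then lock, and nearly all the energy is transferred.

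Waves of unit amplitude and frequency $\sim N$ interact for unit time if they fill a tube of dimensions $N\times1\times\dots\times1$. After rescaling to unit frequency, this tube has mass $N^{n+1-4/(p-1)}$. The mass tends to zero as $N\to\infty$ exactly when $p<1+\frac4{n+1}$.

Several ingredients come from earlier work. Reduction to a finite resonant system is the strategy of \cite{ckstt:torus}. Phase locking under a slow sweep is known in physics as autoresonance \cite{friedland}, \cite{yaakobi}. The approximation is a form of multiphase geometric optics (cf.\ \cite{cds}), followed by a rescaling as in \cite{cct}. The category argument follows \cite{hani}, \cite{gg}. Theorem \ref{main-3} combines the interaction identities of \cite{pv}, \cite{cgt} with corrected densities and fluxes in the spirit of \cite{it}, and with a modified energy in the spirit of \cite{ptv}.

We prove no rate of growth, so we do not show that the polynomial bounds of \cite{ckstt} are attained. The growth in Corollary \ref{unstable} is carried by radiation of small mass, and the stability of $\Sigma$ in $L^2$ is not decided here. Apart from Theorem \ref{main-3}, we also leave open the range $1+\frac4{n+1}\le p<1+\frac4n$.

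\section{Preliminaries: Notation}

We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may always depend on $n,p,s_0,s$; further dependence is announced where it occurs. We put $\la\xi\ra:=(1+|\xi|^2)^{1/2}$,
$$\hat f(\xi):=(2\pi)^{-n/2}\int e^{-ix\cdot\xi}f(x)\,dx,\qquad \|f\|_{H^s}:=\|\la\xi\ra^s\hat f\|_2 .$$
For $f\in L^2$ this norm is defined for all real $s$, with values in $[0,\infty]$. By Fatou's lemma it is lower semicontinuous on $L^2$. The torus $\T^2=(\R/2\pi\Z)^2$ carries its normalized measure.

Until Section \ref{sec-3} we assume $1<p<1+\frac4{n+1}$. Hence
$$\beta:=\frac{p+1}2\in(1,2),\qquad b:=\frac4{p-1}-n>1 .$$

\section{Preliminaries: Strichartz spaces}

We work on a slab $\R^n\times[0,T]$ and write $\|\cdot\|_{q,r}$ for the $L^q_tL^r_x$ norm. In this section $(q,r)$ is the admissible pair $(\frac{4(p+1)}{n(p-1)},p+1)$, and
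$$S:=C_tL^2_x\cap L^q_tL^r_x,\qquad S':=L^1_tL^2_x+L^{q'}_tL^{r'}_x .$$
Solutions with $L^2$ data belong to $S$ \cite{tsutsumi}. The Strichartz estimate (see \cite{caz}) reads $\|z\|_S\lesssim\|z(0)\|_2+\|iz_t+\Delta z\|_{S'}$.

\begin{lemma}\label{stability}
Let $v\in S$ solve $iv_t+\Delta v=F(v)+E$, and suppose that $\|v\|_{\infty,\infty}\le B$ or $\|v\|_{q,r}\le B$. Let $u$ solve \eqref{nls}, and put $\eps:=\|u(0)-v(0)\|_2+\|E\|_{S'}$. If $\eps\le\eps_0(B,T)$, then $\|u-v\|_S\le C(B,T)\eps$.
\end{lemma}

\begin{proof}
With $z:=u-v$ we have $|F(u)-F(v)|\lesssim|v|^{p-1}|z|+|z|^p$. On an interval $[t_0,t_0+\tau]$, H\"older's inequality gives
\begin{equation}\label{holder}
\||f|^{p-1}g\|_{q',r'}\le\tau^\vartheta\|f\|_{q,r}^{p-1}\|g\|_{q,r},\qquad\vartheta:=1-\tfrac{n(p-1)}4\in(0,1).
\end{equation}
If $v$ is bounded, we estimate $|v|^{p-1}z$ in $L^1_tL^2_x$ instead. In either case, for $\tau\le1$,
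$$\|z\|_S\lesssim\|z(t_0)\|_2+\eps+\tau^\vartheta B^{p-1}\|z\|_S+\|z\|_S^p$$
on this interval. Choose $\tau=\tau(B)$ so that the third term can be absorbed. A continuity argument gives $\|z\|_S\lesssim\|z(t_0)\|_2+\eps$ when the right side is small. Now iterate over $O(1+T/\tau)$ intervals.
\end{proof}

In particular $u_0\mapsto u(T)$ is continuous on $L^2$. Next we show that distant solutions can be superposed.

\begin{lemma}\label{superpose}
Let $u,\tilde u$ be solutions with data $u_0,\tilde u_0\in L^2$. Let $u^{x_0}$ be the solution with datum $u_0+\tilde u_0(\cdot-x_0)$. Then for all $T\ge0$ and $s\in\R$,
$$\liminf_{|x_0|\to\infty}\|u^{x_0}(T)\|_{H^s}^2\ge\|u(T)\|_{H^s}^2+\|\tilde u(T)\|_{H^s}^2 .$$
If $T=0$ and $u_0,\tilde u_0\in H^s$, the limit exists and equality holds.
\end{lemma}

\begin{proof}
Put $w:=\tilde u(\cdot-x_0,\cdot)$. Then $u+w$ solves the equation with an error $O(|u|^{p-1}|w|+|u||w|^{p-1})$. This error tends to zero in $L^{q'}_tL^{r'}_x$. Indeed, the parts of $u$ and $\tilde u$ outside a large ball contribute little by \eqref{holder}, and the remaining parts have disjoint supports once $x_0$ is large. By Lemma \ref{stability}, $u^{x_0}(T)-u(T)-w(T)\to0$ in $L^2$.

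Now restrict the integral defining the $H^s$ norm to $|\xi|\le M$. The cross term tends to zero by the Riemann--Lebesgue lemma. Letting $M\to\infty$ gives the inequality. The last assertion follows directly from the Riemann--Lebesgue lemma.
\end{proof}

\section{Preliminaries: A resonant system of four waves}

Let $J\ge2$ be even. Then $D:=2J-1\equiv3\pmod4$, so $\sqrt D$ is irrational. We use the frequencies
$$\xi_0:=0,\qquad\xi_1:=1+\sqrt D,\qquad\xi_2:=1-\sqrt D,\qquad\xi_3:=2J .$$
For $k\in\Z^2$ put
$$\xi(k):=k_1\xi_1+k_2\xi_2,\qquad\Omega(k):=\xi(k)^2-k_1\xi_1^2-k_2\xi_2^2 .$$
Let $k^0:=(0,0)$, $k^1:=(1,0)$, $k^2:=(0,1)$, $k^3:=(J,J)$, so that $\xi(k^j)=\xi_j$.

\begin{lemma}\label{resonance}
The zeros of $\Omega$ are $k^0,k^1,k^2,k^3$. For all other $k$ we have $|\Omega(k)|\ge c(J)\la k\ra^{-2}$.
\end{lemma}

\begin{proof}
With $k_\pm:=k_1\pm k_2$ one finds
$$\Omega(k)=\big[k_+(k_+-2J)+Dk_-^2\big]+\big[2k_-(k_+-1)\big]\sqrt D .$$
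This vanishes only if both brackets do. So either $k_-=0$ and $k_+\in\{0,2J\}$, or $k_+=1$ and $k_-=\pm1$. For other $k$, the product of $\Omega(k)$ with its algebraic conjugate is a non-zero integer, and the conjugate is at most $C(J)\la k\ra^2$ in size.
\end{proof}

For $a=(a_0,\dots,a_3)\in\C^4$ and $\theta\in\T^2$ define
$$U_a(\theta):=\sum_{j=0}^3a_je^{ik^j\cdot\theta},\qquad f_k(a):=\int_{\T^2}F(U_a)e^{-ik\cdot\theta},\qquad\mathcal H(a):=\frac1\beta\int_{\T^2}|U_a|^{2\beta}.$$
Then $f_{k^j}=\mu\,\partial\mathcal H/\partial\bar a_j$. Given $\nu\in[0,1]$ and a real affine function $\omega(t)$, consider
\begin{equation}\label{ode}
i\dot a_j=\nu f_{k^j}(a)+1_{j=3}\,\omega(t)a_3,\qquad j=0,\dots,3 .
\end{equation}
The Hamiltonian $\mu\nu\mathcal H+\omega|a_3|^2$ is invariant under $a_j\mapsto e^{i(\theta_0+k^j\cdot\theta)}a_j$ for $\theta_0\in\R$ and $\theta\in\T^2$. Hence, with $m_j:=|a_j|^2$, the quantities $\sum m_j$, $m_1+Jm_3$ and $m_2+Jm_3$ are conserved.

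Let $0<\delta\le\frac1{100}$ be a constant to be chosen in terms of $p$. The conservation laws show that the compact set $\K$ of those $a$ with
\begin{equation}\label{K}
m_0=1+DI,\quad m_1=m_2=\delta^2-JI,\quad m_3=I\quad\text{for some }0\le I\le\delta^2/J
\end{equation}
is invariant. Near $\K$ we have $|U_a|\ge\frac12$, so $F(U_a(\theta))$ is smooth in $(a,\theta)$ there. Solutions starting in $\K$ are therefore global and depend smoothly on $\nu$. The number
$$y:=JI/\delta^2\in[0,1]$$
is the fraction of the energy $\sum\xi_j^2m_j$ held by the fast wave $a_3$.

We now expand $\mathcal H$. Write $(1+w_1+w_2+w_3)^\beta=\sum_lc_lw^l$, where $l$ runs over multi-indices and $c_l=\binom\beta{|l|}\frac{|l|!}{l!}$. Substitute $w_j=a_je^{ik^j\cdot\theta}/a_0$. Two monomials have the same frequency in $\theta$ exactly when their exponents have the form $l+(0,0,r)$ and $l+(rJ,rJ,0)$ with $r\ge0$. By Parseval's identity,
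\begin{equation}\label{series}
\beta\mathcal H=m_0^\beta\Big(G_0(z)+2\sum_{r\ge1}G_r(z)g^r\cos r\phi\Big),\quad G_r(z):=\sum_lc_{l+(0,0,r)}c_{l+(rJ,rJ,0)}z^l,
\end{equation}
where $z_j:=m_j/m_0$ for $j=1,2,3$, and
$$g:=(z_1z_2)^{J/2}z_3^{1/2},\qquad\phi:=D\arg a_0-J\arg a_1-J\arg a_2+\arg a_3 .$$
Let $h(I,\phi)$ be the restriction of $\mathcal H$ to $\K$. It is even in $\phi$, and smooth for $0<y<1$. In this region, when $\mu=\nu=1$, the system \eqref{ode} implies
\begin{equation}\label{reduced}
\dot I=h_\phi,\qquad\dot\phi=-h_I-\omega(t).
\end{equation}

\begin{lemma}\label{hessian}
There is $\delta=\delta(p)$ such that, for all large even $J$,
$$h_{\phi\phi}(I,0)<0\quad\text{and}\quad h_{II}(I,0)<0\qquad\text{whenever }2^{-J}\le y\le1-2^{-J}.$$
\end{lemma}

\begin{proof}
The numbers $|\binom\beta m|$ are at most $2$ and decrease for $m\ge1$. Hence $|c_l|\le2\cdot3^{|l|}$, and
\begin{equation}\label{G-bound}
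|G_r(z)|\le8\cdot3^{(2J+1)r},\qquad|g|\le\delta^{2J+1}
\end{equation}
for all complex $z$ with $|z_j|\le\delta^2$.

We first bound $G_1$ from below on $\K$. Since $1<\beta<2$,
$$c_{(J,J,0)}=\binom\beta{2J}\binom{2J}J\ge\frac{\beta(\beta-1)(2-\beta)}{(2J)^3}\,2^J\ge1$$
for large $J$. Vandermonde's identity gives
$$\binom{2J+l_1+l_2}{J+l_1}\le2^{l_1+l_2}\binom{2J}J,\qquad\binom{2J+|l|}{l_3}\le2^{|l|}(2J)^{l_3},$$
and therefore $|c_{l+(J,J,0)}|\le4^{|l|}J^{l_3}c_{(J,J,0)}$. On $\K$ we have $z_1,z_2,Jz_3\le\delta^2$, so
$$G_1\ge c_{(J,J,0)}\Big(\beta-6\sum_{l\ne0}(12\delta^2)^{|l|}\Big)\ge\frac12 .$$
By \eqref{G-bound}, $\sum_{r\ge2}r^2|G_r|g^{r-1}\le8\sum_{r\ge2}r^2(9\delta)^{(2J+1)(r-1)}<\frac14$. Thus
$$-\beta h_{\phi\phi}(I,0)=2m_0^\beta\sum_{r\ge1}r^2G_rg^r>0 .$$

For the second derivative in $I$, begin with the term $P(m):=m_0^\beta G_0(z)$. It does not depend on $J$ and is smooth near $m=(1,0,0,0)$. We have
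$$G_0(z)=1+\beta^2\sum z_j+\binom\beta2^2\Big(2\big(\sum z_j\big)^2-\sum z_j^2\Big)+O(|z|^3).$$
So the second derivative of $P$ at $(1,0,0,0)$, in the direction $dm/dI=(D,-J,-J,1)$, is
$$\beta(\beta-1)\Big[(\beta^2-3\beta+1)D^2-\beta(\beta-1)\big(J^2+\tfrac12\big)\Big]\le-\beta(\beta-1)J^2,$$
because $\beta^2-3\beta+1\le-1$. Moving to a point \eqref{K} changes this derivative by $O(\delta^2J^2)$. We fix $\delta$ so small that $\partial_I^2P\le-\frac12\beta(\beta-1)J^2$ on $\K$.

At $\phi=0$, the rest of \eqref{series} extends holomorphically in $y$ to the disc $|y-\frac12|<\frac12$. There $|z_j|\le\delta^2$, so the extension is $O((3\delta)^{2J+1})$ by \eqref{G-bound}. By Cauchy's estimate, its second derivative in $I$ is $O(J^2\delta^{-4}4^J(3\delta)^{2J+1})$ in the stated range of $y$. This is $o(J^2)$ as $J\to\infty$.
\end{proof}

From now on $\delta$ is fixed. A slow sweep converts almost all of the energy, in either direction.

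\begin{lemma}\label{conversion}
Let $\mu=\pm1$, $\nu=1$, and let $J$ be large and even. There are $T>0$, an affine $\omega$, and a solution $a:[0,T]\to\K$ of \eqref{ode} with
\begin{equation}\label{up}
y(0)\le2^{1-J},\qquad y(T)\ge1-2^{1-J}.
\end{equation}
The same is true with \eqref{up} replaced by
\begin{equation}\label{down}
y(0)\ge1-2^{1-J},\qquad y(T)\le2^{1-J}.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $(a,\omega)$ by $(\bar a,-\omega)$ changes the sign of $\mu$. Replacing it by $(\bar a(T-t),\omega(T-t))$ exchanges \eqref{up} and \eqref{down}. So it suffices to prove \eqref{up} for $\mu=1$. In this proof constants may depend on $J$.

Let $I_-<I_+$ correspond to $y=2^{-J}$ and $y=1-2^{-J}$. By Lemma \ref{hessian}, $I\mapsto-h_I(I,0)$ maps $[I_-,I_+]$ increasingly onto an interval $[\omega_-,\omega_+]$, with a smooth inverse $I_*$. Put $\phi_*:=I_*'/h_{\phi\phi}(I_*,0)$. For small $\kappa>0$ define
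$$\omega(t):=\omega_-+\kappa t,\qquad T:=\frac{\omega_+-\omega_-}\kappa,\qquad Z(t):=\big(I_*(\omega(t)),\ \kappa\phi_*(\omega(t))\big).$$
Since $h$ is even in $\phi$, we have $h_\phi(Z)=\kappa I_*'+O(\kappa^2)$ and $h_I(Z)+\omega=O(\kappa^2)$. Hence $Z$ solves \eqref{reduced} up to an error $O(\kappa^2)$. Also $\dot Z=O(\kappa)$.

Take a solution of \eqref{ode} in $\K$ with $(I,\phi)=Z(0)$ at time zero, and write $(I,\phi)=Z+\zeta$. Set
$$E(t,\zeta):=h(Z)+\nabla h(Z)\cdot\zeta-h(Z+\zeta).$$
As $h_{I\phi}(I,0)=0$, Lemma \ref{hessian} shows that $\nabla^2h$ is negative definite near $[I_-,I_+]\times\{0\}$. So $E\sim|\zeta|^2$ while $\zeta$ and $\kappa$ are small. Moreover
$$\partial_tE=O(\kappa|\zeta|^2),\qquad\dot\zeta=(-\partial_{\zeta_2}E,\ \partial_{\zeta_1}E)+O(\kappa^2).$$
It follows that
$$\Big|\frac d{dt}E(t,\zeta(t))\Big|\lesssim\kappa|\zeta|^2+\kappa^2|\zeta|\lesssim\kappa E+\kappa^3 .$$
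Since $\kappa T\lesssim1$, Gronwall's inequality and a continuity argument give $\zeta=O(\kappa)$ on $[0,T]$. This yields \eqref{up} for small $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{main-1}}

{\bf Step 0. The transference lemma.}

The next lemma, proved in Steps 2--4, reproduces solutions of \eqref{ode} by solutions of \eqref{nls} with arbitrarily small mass.

\begin{lemma}\label{transfer}
Let $a:[0,T]\to\K$ solve \eqref{ode}, with $T>0$, $\nu=1$ and $\omega$ affine. Let $\Lambda>0$ and $\xi_*\in\R$, and put
$$W_s(t):=\sum_{j=0}^3\la\Lambda(\xi_j-\xi_*)\ra^{2s}|a_j(t)|^2 .$$
There are solutions $u_N$ of \eqref{nls} with Schwartz data, positive numbers $c_N\to0$, and times $T_N\to\infty$, such that for every real $s$
$$\lim_{N\to\infty}\frac{\|u_N(0)\|_{H^s}^2}{c_N}=C_1W_s(0),\qquad\liminf_{N\to\infty}\frac{\|u_N(T_N)\|_{H^s}^2}{c_N}\ge C_2W_s(T).$$
The constants $C_1,C_2>0$ depend only on $n$.
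\end{lemma}

{\bf Step 1. Lemma \ref{transfer} implies the theorem.}

We claim that $W_s(T)/W_{s_0}(0)$ can be made arbitrarily large. Recall \eqref{K}, and that $|\xi_1|\sim|\xi_2|\sim J^{1/2}$ and $\xi_3=2J$. Since \eqref{trivial} fails, one of the following three cases holds.

\emph{Case 1: $s>1$ and $s_0\ge0$.} Take $a$ as in \eqref{up}, $\xi_*=0$ and $\Lambda=J^{-1/2}$. Then
$$W_{s_0}(0)\lesssim1+J^{s_0}2^{-J}\lesssim1,\qquad W_s(T)\gtrsim J^{s-1}.$$

\emph{Case 2: $s>0$ and $0\le s_0<1$.} Take $a$ as in \eqref{down}, $\xi_*=0$ and $\Lambda=J^{-s_0/2}$. Then
$$W_{s_0}(0)\lesssim1+J2^{-J}+J^{(2-s_0)s_0-1}\lesssim1,\qquad W_s(T)\gtrsim J^{(1-s_0)s}.$$

\emph{Case 3: $s_0<0$.} Take $a$ as in \eqref{up} and $\xi_*=\xi_3$. Choose $\Lambda$ so large that $\Lambda^{2s_0}\le2^{-J}/J$. Then
$$W_{s_0}(0)\lesssim2^{-J}/J,\qquad W_s(T)\gtrsim1/J .$$

In each case the claim follows on taking $J$ large. By Lemma \ref{transfer}, there are therefore a solution $u$ with Schwartz datum and a time $T'\ge K$ such that
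$$0<\|u(0)\|_{H^{s_0}}\le\sigma/2,\qquad\|u(T')\|_{H^s}\ge4K\sigma^{-1}\|u(0)\|_{H^{s_0}}.$$
Choose an integer $m$ with $\sigma^2/4\le m\|u(0)\|_{H^{s_0}}^2\le\sigma^2/2$. Applying Lemma \ref{superpose} repeatedly, we add $m$ sufficiently distant translates of $u(0)$. The sum has $H^{s_0}$ norm at most $\sigma$, and its solution has $H^s$ norm at least $K$ at time $T'$. This proves Theorem \ref{main-1}, given Lemma \ref{transfer}.

\medskip
{\bf Step 2. The phases.}

In Steps 2--4 the objects $J,T,\omega,a,\Lambda,\xi_*$ are fixed, and constants may depend on them but not on the large parameter $N$. Since $b>1$, we can fix $\gamma>0$ with
\begin{equation}\label{gamma}
n\gamma<b-1,\qquad(n+4)\gamma\le1 .
\end{equation}
Put $R:=N^\gamma$ and $V:=NR^n$. Write $x=(x_1,x')\in\R\times\R^{n-1}$ and introduce the slow variables
$$X:=\frac{x_1}N,\qquad Y=(Y_1,Y'):=\Big(\frac{x_1}{NR},\frac{x'}R\Big).$$
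Thus $dx=V\,dY$ and $|X|\le R|Y|$.

Write $\omega(t)=\omega_0+\kappa t$. Choose real polynomials $\psi_1,\psi_2$ of degree at most two with
$$2J(\xi_3-\xi_1)\psi_1'(X)=\omega_0+\frac{\kappa X}{2(\xi_2-\xi_1)},\qquad2J(\xi_3-\xi_2)\psi_2'(X)=-\frac{\kappa X}{2(\xi_2-\xi_1)}.$$
Below, $\psi_l$ and its derivatives are evaluated at $X-2\xi_lt$. Define
$$\Theta_l:=N\xi_lx_1-N^2\xi_l^2t+\psi_l\quad(l=1,2),\qquad\Phi_k:=k_1\Theta_1+k_2\Theta_2 .$$
A direct computation gives
$$\partial_t\Phi_k+|\nabla\Phi_k|^2=N^2\Omega(k)+\omega_k+N^{-2}(k_1\psi_1'+k_2\psi_2')^2,$$
where
$$\omega_k:=2\sum_{l=1,2}k_l(\xi(k)-\xi_l)\psi_l'=O(\la k\ra^2R\la Y\ra).$$
Clearly $\omega_k=0$ for $k=k^0,k^1,k^2$. By the choice of the $\psi_l$, the dependence on $X$ cancels for $k=k^3$, and $\omega_{k^3}=\omega(t)$. This is how the autonomous equation \eqref{nls} produces the sweep in \eqref{ode}.

Fix a smooth function $d\ge0$ on $\R^n$ that vanishes for $|Y|\le1$ and equals $|Y|$ for $|Y|\ge2$. Put $\chi:=e^{-d}$. Then $\chi^{p-1}$ is bounded with all its derivatives, and so are the coefficients of
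$$\mathcal L_1B:=2i\chi^{-1}\partial_{Y_1}(\chi B),\qquad\mathcal L_2B:=\chi^{-1}\Delta_{Y'}(\chi B).$$
(When $n=1$, $\mathcal L_2=0$.) For $B=B(Y,t)$ and $0\le t\le T$ we obtain
\begin{equation}\label{wkb}
\begin{split}
&(i\partial_t+\Delta)(\chi Be^{i\Phi_k})\\
&\quad=\chi e^{i\Phi_k}\big(i\partial_t+R^{-1}\xi(k)\mathcal L_1+R^{-2}\mathcal L_2-\omega_k-N^2\Omega(k)\big)B\\
&\qquad+O\big(\la k\ra^2\|B\|_{C^2}N^{-2}R^2\la Y\ra^2\chi\big).
\end{split}
\end{equation}
The error collects the terms containing $\partial_{x_1}^2(\chi B)$, $N^{-1}\psi_l'\partial_{x_1}(\chi B)$, $N^{-2}\psi_l''$ and $N^{-2}(k_1\psi_1'+k_2\psi_2')^2$.

\medskip
{\bf Step 3. The amplitudes and the exact solution.}

Call a function of $(Y,t)\in\R^n\times[0,T]$ \emph{tame} if it and all its derivatives are bounded, uniformly in $N$. We construct a tame $A=(A_0,\dots,A_3)$ with $A(Y,0)=a(0)$ and
\begin{equation}\label{amplitude}
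\big(i\partial_t+R^{-1}\xi_j\mathcal L_1+R^{-2}\mathcal L_2-1_{j=3}\,\omega\big)A_j=\chi^{p-1}f_{k^j}(A)+O(N^{-2}).
\end{equation}

Fix an integer $M\ge2/\gamma$. Insert $A=\sum_{m=0}^MR^{-m}A^{(m)}$ and expand in powers of $R^{-1}$. At order zero we let $A^{(0)}(Y,\cdot)$ solve \eqref{ode} with $\nu=\chi(Y)^{p-1}$ and initial value $a(0)$. It takes values in $\K$, and it is tame by smooth dependence on $\nu\in[0,1]$. Moreover
\begin{equation}\label{core}
A^{(0)}(Y,t)=a(t)\qquad\text{for }|Y|\le1 .
\end{equation}
At order $m\ge1$ we get a real-linear ordinary differential equation in $t$ for $A^{(m)}$. Its coefficients and forcing term are tame functions determined by $A^{(0)},\dots,A^{(m-1)}$. Its solution with zero initial value is tame by Gronwall's inequality. For large $N$, the function $A$ takes values in a fixed compact neighborhood of $\K$ on which $F(U_a(\theta))$ is smooth. Taylor's theorem now gives \eqref{amplitude}, since $R^{-M}\le N^{-2}$. The same smoothness gives
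\begin{equation}\label{decay}
\|\chi^{p-1}f_k(A)\|_{C^2}\lesssim\la k\ra^{-10}.
\end{equation}

Define
$$v:=\chi\sum_{j=0}^3A_je^{i\Phi_{k^j}},\qquad w:=-N^{-2}\chi^p\sum_{\Omega(k)\ne0}\frac{f_k(A)}{\Omega(k)}e^{i\Phi_k}.$$
Since $v=\chi U_A(\Theta)$, we have $F(v)=\chi^p\sum_kf_k(A)e^{i\Phi_k}$. By Lemma \ref{resonance} and \eqref{decay}, $w=O(N^{-2}\chi)$, and we may apply \eqref{wkb} to $w$ term by term. Up to errors $O(N^{-2}R^2\la Y\ra^2\chi)$, the function $(i\partial_t+\Delta)w$ is the sum of the terms of $F(v)$ with $\Omega(k)\ne0$. By \eqref{amplitude}, $(i\partial_t+\Delta)v$ is the sum of the other four, up to errors of the same size. Finally $F(v+w)-F(v)=O(N^{-2}\chi)$. Hence, by \eqref{gamma},
$$\|(i\partial_t+\Delta)(v+w)-F(v+w)\|_{\infty,2}+\|w\|_{\infty,2}\lesssim N^{-2}R^2V^{1/2}\le N^{-1}.$$

Let $u$ solve \eqref{nls} with the Schwartz datum $v(0)$. As $v+w$ is bounded pointwise, uniformly in $N$, Lemma \ref{stability} gives
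\begin{equation}\label{close}
\|u(T)-v(T)\|_2\lesssim N^{-1}.
\end{equation}

\medskip
{\bf Step 4. Rescaling.}

Put $\lambda:=\Lambda/N$ and $\eta:=\Lambda\xi_*$. By scaling and Galilean invariance,
$$u_N(x,t):=e^{-i\eta x_1-i\eta^2t}\lambda^{2/(p-1)}u\big(\lambda(x+2\eta te_1),\lambda^2t\big)$$
solves \eqref{nls}. Define $v_N$ from $v$ by the same formula, and set
$$T_N:=T/\lambda^2,\qquad c_N:=\lambda^bV=\Lambda^bN^{1+n\gamma-b}.$$
Then $T_N\to\infty$, and $c_N\to0$ by \eqref{gamma}.

Fix $t\in\{0,T\}$ and write $v(t)=\sum_je^{iN\xi_jx_1}g_j$, according to the four terms in the definition of $v$. Since $\partial_{x_1}\psi_l=O(N^{-1}R\la Y\ra)$ and $R\le N$,
$$V^{-1}\|g_j\|_2^2\to M_j(t):=\int\chi^2|A_j^{(0)}(Y,t)|^2\,dY,\qquad\|\nabla^mg_j\|_2^2\le C_mV\quad(m\ge1).$$
Therefore $v_N(t/\lambda^2)=\sum_je^{i\Lambda(\xi_j-\xi_*)x_1}\tilde g_j$, where
$$c_N^{-1}\|\tilde g_j\|_2^2\to M_j(t),\qquad c_N^{-1}\|\nabla^m\tilde g_j\|_2^2\le C_m\lambda^{2m}\to0\quad(m\ge1).$$
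So the Fourier transforms of the four terms concentrate at the distinct points $\Lambda(\xi_j-\xi_*)e_1$, and
$$c_N^{-1}\|v_N(t/\lambda^2)\|_{H^s}^2\to\sum_j\la\Lambda(\xi_j-\xi_*)\ra^{2s}M_j(t).$$
The limit is unchanged if the integral defining the norm is restricted to an open ball containing these four points.

At $t=0$ we have $u_N(0)=v_N(0)$ and $M_j(0)=\|\chi\|_2^2|a_j(0)|^2$. This is the first assertion of Lemma \ref{transfer}, with $C_1=\|\chi\|_2^2$. At $t=T$, \eqref{close} gives $\|u_N(T_N)-v_N(T_N)\|_2^2=o(c_N)$, so we may replace $v_N$ by $u_N$ in the restricted integral. By \eqref{core}, $M_j(T)\ge C_2|a_j(T)|^2$, where $C_2$ is the volume of the unit ball. This gives the second assertion. Lemma \ref{transfer} and Theorem \ref{main-1} are proved.

\section{Proof of Theorem \ref{main-2}}

For $s>s_*$ and $K\ge1$, let $\mathcal G(s,K)$ be the set of $u_0\in H^{s_0}$ whose solution obeys $\|u(t)\|_{H^s}>K$ for some $t\ge K$. This set is open, because $u_0\mapsto u(t)$ is continuous on $L^2$ and the $H^s$ norm is lower semicontinuous there.

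To see that it is dense, let $u_0\in H^{s_0}$ and $\sigma>0$. Take $m:=s_0$ if $s_0<\infty$, and let $m\ge1$ be arbitrary if $s_0=\infty$. Condition \eqref{trivial} fails with $m$ in place of $s_0$. So Theorem \ref{main-1} provides a Schwartz datum $\tilde u_0$ and a time $T\ge K$ with $\|\tilde u_0\|_{H^m}\le\sigma$ and $\|\tilde u(T)\|_{H^s}\ge2K$. By Lemma \ref{superpose}, $u_0+\tilde u_0(\cdot-x_0)\in\mathcal G(s,K)$ for large $x_0$. This datum lies within $\sigma$ of $u_0$ in $H^m$.

By Baire's theorem, $\mathcal G:=\bigcap_{K=1}^\infty\mathcal G(s_*+1/K,K)$ is a dense $G_\delta$ set. Its elements have the required behavior as $t\to+\infty$. Complex conjugation is a homeomorphism of $H^{s_0}$ that reverses time. Intersecting $\mathcal G$ with its image under conjugation completes the proof.

\section{Proof of Theorem \ref{main-3}}\label{sec-3}

Now $n=1$, $\mu=1$ and $\alpha:=\frac{p-1}2\ge1$. Constants may depend on $\|u_0\|_{H^1}$, so the conservation laws give $\|u(t)\|_{H^1}+\|u(t)\|_\infty\lesssim1$. Since $F\in C^3$, data in $H^3$ yield global solutions in $C_tH^3\cap C^1_tH^1$ (see \cite[Section 4.10]{caz}). By continuous dependence in $H^1$ and lower semicontinuity, it suffices to treat such data. By time reversal we may work on an interval $[0,T]$. Put $M:=\sup_{[0,T]}\|u_{xx}\|_2$, and
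$$\rho:=|u|^2,\quad f:=\rho^\alpha,\quad j:=\Im(\bar uu_x),\quad e:=|u_x|^2,\quad\ell:=\Im(\bar u_xu_{xx}).$$
Our aim is to control the spacetime integral of
$$\D:=j_x^2+\rho_{xx}^2+(j\rho_x/\rho)^2+(\rho_x^2/\rho)^2 .$$

Zeros of $u$ cause no difficulty. Each term below is a monomial in derivatives of $u,\bar u$, times a homogeneous function of $u$ of degree at least $0$ that is smooth for $u\neq0$. Terms with negative powers of $\rho$ are set to zero where $u=0$. Whenever we differentiate a non-polynomial term, its degree in $u$ is at least $1$, so the coefficient is locally Lipschitz. Also $u_x=u_{xx}=0$ almost everywhere on $\{u=0\}$. Hence identities need only be checked where $u\ne0$.

\medskip
{\bf Step 1. Local identities.}

We have $\bar uu_x=\frac12\rho_x+ij$, $\bar uu_{xx}=\frac12\rho_{xx}-e+ij_x$ and $\bar u_xu_{xx}=\frac12e_x+i\ell$. Taking products gives
\begin{gather}
\rho e=j^2+\tfrac14\rho_x^2,\qquad\rho\ell=je+\tfrac12(\rho_xj_x-j\rho_{xx}),\label{alg-1}\\
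\rho|u_{xx}|^2=j_x^2+(\tfrac12\rho_{xx}-e)^2,\qquad e^2-j\ell=\tfrac12e\rho_{xx}-\tfrac14\rho_xe_x .\label{alg-2}
\end{gather}
The equations for $u$ and $u_x$ give
\begin{gather*}
\rho_t+2j_x=0,\qquad j_t+\Pi_x=0,\qquad e_t+2\ell_x=-2f_xj,\\
\ell_t+(2|u_{xx}|^2-\tfrac12e_{xx})_x=-3f_xe-\tfrac12\alpha(\alpha-1)\rho^{\alpha-2}\rho_x^3
\end{gather*}
in the sense of distributions, where $\Pi:=2e-\frac12\rho_{xx}+\frac\alpha{\alpha+1}\rho f$. Next, $(fj)_t=-\alpha\rho^{\alpha-1}(j^2)_x-f\Pi_x$. Substituting for $j^2$ from \eqref{alg-1}, we find
$$(fj)_t+\Gamma_x=(\alpha+1)f_xe,\qquad\Gamma:=(\alpha+2)fe-\tfrac12f\rho_{xx}+\tfrac\alpha{2\alpha+1}\rho f^2 .$$
So the corrected densities $\tilde e:=e+\frac1{\alpha+1}\rho f$ and $\tilde\ell:=\ell+\frac3{\alpha+1}fj$ obey
\begin{gather*}
\tilde e_t+2(\ell+fj)_x=0,\\
\tilde\ell_t+\big(2|u_{xx}|^2-\tfrac12e_{xx}+\tfrac3{\alpha+1}\Gamma\big)_x=-\tfrac12\alpha(\alpha-1)\rho^{\alpha-2}\rho_x^3 .
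\end{gather*}
Because $\alpha\ge1$ and $\rho\lesssim1$, the last right-hand side is $O(|\rho_x|\D^{1/2})$.

\medskip
{\bf Step 2. Spacetime bounds.}

Write $[A,B]:=\iint_{x'<x}A(x')B(x)\,dx'dx$. If $A_t+P_x=0$ and $B_t+P'_x=G$, with $A,B,P,P',G$ integrable, then
$$\frac d{dt}[A,B]=\int(AP'-PB)\,dx+[A,G].$$
With \eqref{alg-1} this gives $\frac d{dt}[\rho,j]=\int(\rho_x^2+\frac\alpha{\alpha+1}\rho^2f)$. We recover the estimate of \cite{pv}, \cite{cgt},
\begin{equation}\label{morawetz}
\int_0^T\!\!\int\rho_x^2\lesssim1 .
\end{equation}

Now consider $\mathcal M:=[\rho,\tilde\ell]+2[\tilde e,j]$, which is $O(1+M)$. We have
$$\frac{d\mathcal M}{dt}=\mathcal Q_0+\mathcal Q_1+O\Big(\int|\rho_x|\D^{1/2}\Big),$$
where
\begin{align*}
\mathcal Q_0&:=\int\big(2\rho|u_{xx}|^2-\tfrac12\rho e_{xx}-2j\ell\big)+2\int\big(2e^2-\tfrac12e\rho_{xx}-2j\ell\big),\\
\mathcal Q_1&:=\frac3{\alpha+1}\int(\rho\Gamma-2fj^2)+2\int\Big(\frac{\alpha\rho fe+\rho f\Pi}{\alpha+1}-2fj^2\Big).
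\end{align*}
Using $j^2\le\rho e$ and $\int\rho f\rho_{xx}\le0$, we get
$$\mathcal Q_1\ge\Big(\frac{3\alpha}{\alpha+1}-\frac{2\alpha}{\alpha+1}\Big)\int\rho fe\ge0 .$$
By \eqref{alg-2}, $\int(e^2-j\ell)=\frac34\int e\rho_{xx}$, and then $\mathcal Q_0=\int(2j_x^2+\frac12\rho_{xx}^2+e\rho_{xx})$. Substitute for $e$ from \eqref{alg-1} and integrate by parts. The result is
$$\mathcal Q_0=\int\Big(j_x^2+\big(j_x-j\rho_x/\rho\big)^2+\tfrac12\rho_{xx}^2+\tfrac1{12}\big(\rho_x^2/\rho\big)^2\Big)\gtrsim\int\D .$$
We integrate in time and absorb the error term, using \eqref{morawetz} and the Cauchy--Schwarz inequality. This yields
\begin{equation}\label{D-bound}
\int_0^T\!\!\int\D\lesssim1+M .
\end{equation}

\medskip
{\bf Step 3. The modified energy.}

Put $\mathcal Z:=\alpha\int\rho^{\alpha-3}\rho_xj^3$. From \eqref{alg-1} and $\rho^{\alpha-1}\lesssim1$ we obtain
$$\int f_x\ell=\mathcal Z+O\Big(\int\D\Big),\qquad\alpha\int\rho^{\alpha-1}ej_x=-\frac{\alpha-2}3\mathcal Z+O\Big(\int\D\Big);$$
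for the second formula, write $j^2j_x=\frac13(j^3)_x$ and integrate by parts. Also $f_{xx}j_x=O(\D)$. Therefore
$$\frac d{dt}\int|u_{xx}|^2=-2\int f_{xx}j_x-4\int f_x\ell=-4\mathcal Z+O\Big(\int\D\Big),$$
while
\begin{align*}
\frac d{dt}\int\Big(fe+\frac{\rho f^2}{2(2\alpha+1)}\Big)&=-2\alpha\int\rho^{\alpha-1}ej_x+2\int f_x\ell\\
&=\frac{2(\alpha+1)}3\mathcal Z+O\Big(\int\D\Big).
\end{align*}
The terms in $\mathcal Z$ cancel in the derivative of
$$\mathcal E:=\int|u_{xx}|^2+\frac6{\alpha+1}\int\Big(fe+\frac{\rho f^2}{2(2\alpha+1)}\Big)=\|u_{xx}\|_2^2+O(1).$$
So \eqref{D-bound} gives $M^2\le\|\partial_x^2u_0\|_2^2+C(1+M)$. Hence $M\le\|\partial_x^2u_0\|_2+C'$, with $C'$ independent of $T$. This proves Theorem \ref{main-3}.

\end{document}
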